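\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand\C{{\bf C}}
\newcommand\Q{{\bf Q}}
\newcommand\R{{\bf R}}
\newcommand\D{{\bf D}}
\renewcommand\P{{\bf P}}
\renewcommand\L{{\bf L}}
\newcommand\Hyp{{\bf H}}
\renewcommand\O{\mathcal{O}}
\newcommand\T{\mathcal{T}}
\newcommand\F{\mathcal{F}}
\newcommand\del{\partial}
\newcommand\eps{\varepsilon}
\renewcommand\phi{\varphi}
\newcommand\Rat{\operatorname{Rat}}
\newcommand\Crit{\operatorname{Crit}}
\newcommand\ord{\operatorname{ord}}
\newcommand\diam{\operatorname{diam}}
\newcommand\dist{\operatorname{dist}}
\newcommand\lev{\operatorname{lev}}
\newcommand\vol{\operatorname{vol}}
\newcommand\Res{\operatorname{Res}}

\begin{document}

\title[Hyperbolicity at the boundary of moduli space]{Density of hyperbolicity at the boundary of the moduli space of rational maps}
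\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\L$ be the completed field of complex Puiseux series. A degenerating family of complex rational maps defines a rational map over $\L$, which is called hyperbolic if its Julia set contains no critical point. It is shown that, in every degree $d\geq 2$, the hyperbolic maps contain an open and dense subset of $\Rat_d(\L)$. This is the analogue over $\L$ of Fatou's conjecture. In any compactification of the moduli space $M_d$, the degenerations through a very general point of a boundary divisor are hyperbolic, and the Lyapunov exponent grows along them at a rational rate. The main tool is a non-archimedean form of Thurston's contraction principle, with a constant independent of the number of poles.
\end{abstract}

\maketitle

\section{Introduction}

Fix $d\geq 2$. Let $\Rat_d$ be the space of rational maps of degree $d$, and let $M_d$ be the moduli space of their conjugacy classes. The space $M_d$ is not compact. Our goal is to determine, in every degree, what the critical points do in a typical family that leaves it.

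\bigskip\noindent{\bf Disks through the boundary.}
Building on work of Milnor \cite{Mi} and Epstein \cite{Ep1}, DeMarco \cite{De1} studied the boundary of $M_2$ by following the iterates along holomorphic disks. She found that infinitely many blow-ups of $\overline{M}_2\simeq\P^2$ are needed to resolve the iterate maps, and she identified the limiting dynamics over each boundary curve. It is $z\mapsto az$ over the line at infinity, and $z\mapsto z+\tau+1/z$, for a suitable iterate, over each exceptional curve. No such list is available in higher degrees. DeMarco and Faber \cite{DF1} described the limit of the maximal measures along any disk. Kiwi and Nie \cite{KN2} showed that the limits of the iterates always determine the limit of the barycentered measures. These results apply to all degenerations alike, and they do not distinguish the typical ones.

Following Kiwi \cite{Ki1}, \cite{Ki2}, we regard a family $f_t$ with meromorphic coefficients as a single map over the field $\L$, the completion of $\bigcup_e\C((t^{1/e}))$ for the absolute value with $|t|=e^{-1}$. The {\bf Julia set} $J(f)\subset\P^1(\L)$ is the set of points at which the iterates of $f$ are not equicontinuous in the chordal metric. As in Benedetto \cite{Be1}, the map is {\bf hyperbolic} if $J(f)$ contains no critical point.

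\bigskip\noindent{\bf Density of hyperbolicity.}
The main theorem is the counterpart over $\L$ of Fatou's conjecture.

\begin{theorem}\label{density}
For every $d\geq 2$, the hyperbolic maps contain an open and dense subset of $\Rat_d(\L)$.
\end{theorem}

\noindent
The perturbation is explicit. Given $f_t$ and an integer $N$, add $t^Ns$ to the coefficients of $f_t$ in an affine chart of $\Rat_d$. For every $s\in\C^{2d+1}$ outside a countable union of hypersurfaces, the new family is hyperbolic. It stays hyperbolic when its terms of order greater than $N$ are changed arbitrarily.

There is also a statement about each boundary divisor, on any model of the moduli space.

\begin{theorem}\label{divisor}
Let $X$ be a normal complex variety containing $M_d$ as a dense Zariski open set, and let $Y\subset X-M_d$ be a prime divisor. There is a countable union $Z$ of proper subvarieties of $Y$ with the following property. Every holomorphic disk $\Delta:\D\to X$ with $\Delta(0)\in Y-Z$ and $\Delta(\D)\not\subset Y$ defines a hyperbolic conjugacy class over $\L$.
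\end{theorem}

Let $L(f)$ be the Lyapunov exponent of a complex rational map for its measure of maximal entropy.

\begin{cor}\label{rational}
Along every disk as in Theorem \ref{divisor},
$$L(\Delta(t))=\lambda\log|t|^{-1}+o(\log|t|^{-1})$$
for a rational number $\lambda$.
\end{cor}

\noindent
The expansion with a real number $\lambda$ is known for all disks \cite{De3}, so the content of the corollary is the rationality. The local heights that make up $\lambda$ can be irrational at points of the Julia set \cite{DG}.

\bigskip\noindent{\bf Earlier work.}
Kiwi described the parameter spaces over $\L$ of cubic polynomials \cite{Ki1} and of quadratic rational maps \cite{Ki2}. In these families only one critical point is free, and puzzle methods apply. Kiwi and Nie \cite{KN1} characterized the tame polynomials, of any degree, that are limits of polynomials whose critical points all escape. Their argument uses the basin of infinity. To our knowledge, density of hyperbolicity was not known for rational maps of any degree $d\geq3$.

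\bigskip\noindent{\bf Rigidity.}
Over $\C$, structurally stable maps are dense \cite{MSS}, and the open problem is to show that a critical point cannot remain in the Julia set under all small perturbations. We prove an infinitesimal form of this statement.

Let $k$ be an algebraically closed field of characteristic zero, and let $K_0=k((t))$. We say that $f\in K_0(z)$ is {\bf free of relations} if it has $2d-2$ distinct critical points, whose forward orbits are infinite and pairwise disjoint. Let $\Crit$ be the set of critical points and $V=f(\Crit)$. Put
$$V_J=V\cap J(f),\qquad P=\bigcup_{n\geq 0}f^n(V_J).$$
Suppose that $\infty$ is a non-repelling fixed point, so that $P\cup V$ is bounded. A tangent vector to $\Rat_d$ at $f$ is a rational function $\xi=\frac{d}{d\eps}f_\eps|_{\eps=0}$. We call $\xi$ {\bf Lipschitz} if there is a Lipschitz function $\eta$ on $P\cup V$ such that
\begin{equation}\label{motion}
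\eta(f(c))=\xi(c)\quad(c\in\Crit),\qquad
\eta(f(x))=f'(x)\eta(x)+\xi(x)\quad(x\in P).
\end{equation}
Thus $\eta$ is the velocity of the critical orbits under the perturbation.

\begin{theorem}\label{rigidity}
Suppose that $f\in K_0(z)$ is free of relations, has its critical points in $K_0$, and has a non-repelling fixed point at $\infty$. If every tangent vector at $f$ is Lipschitz, then $f$ is hyperbolic.
\end{theorem}

\noindent
No assumption of expansion or non-recurrence is made on the critical orbits. Theorems \ref{density} and \ref{divisor} follow because, for a generic degeneration, derivations of the field $K_0$ supply the functions $\eta$.

The proof starts from Thurston's principle that push-forward contracts integrable quadratic differentials \cite{DH}. Its use for transversality is due to Tsujii \cite{Ts}, Epstein \cite{Ep2} and Levin \cite{Le}. Over $K_0$ the operator $f_*$ need not contract strictly. We show instead that
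$$\|q\|\leq C\,\|q-f_*q\|$$
for all $q$ with simple poles in $P$, where $C$ does not depend on the number of poles. We then compare this with a determinant that tends to zero as more poles are admitted. The norm on differentials is a special case of Temkin's \cite{Te}. The disks of \S\ref{disks} are close in spirit to the Markov partitions of DeMarco and Faber \cite{DF2}.

\bigskip\noindent{\bf Outline of the paper.}
Section \ref{tree} sets up the norms. In Section \ref{transfer} we carry the complex contraction principle over to a non-archimedean field. Section \ref{disks} constructs disks around $P$, and Section \ref{contraction} contains the uniform estimate. Theorem \ref{rigidity} is proved in Section \ref{determinant}, Theorems \ref{density} and \ref{divisor} in Section \ref{generic}, and Corollary \ref{rational} in Section \ref{lyapunov}. Section \ref{final} gives an example and says what remains open.

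\bigskip
\section{Quadratic differentials on the tree}\label{tree}

In this section we fix notation and define the norms. Here and in \S\ref{transfer}, $K$ is any algebraically closed field that is complete for a nontrivial non-archimedean absolute value and has residue characteristic zero. Its valuation ring is $\O$, with maximal ideal $\mathfrak m$. The background can be found in \cite{BR} and \cite{Be2}.

\bigskip\noindent{\bf The tree.}
Write $D(a,r)$ and $\overline D(a,r)$ for open and closed disks in $K$. For $r>0$, the formula $|\sum c_j(z-a)^j|=\max|c_j|r^j$ defines an absolute value $\zeta=\zeta_{a,r}$ on $K(z)$. We put $\diam\zeta=r$ and call $\overline D(a,r)$ the disk of $\zeta$. These absolute values form an $\R$-tree $\Hyp$, in which $\zeta_{a,r}$ and $\zeta_{a,r'}$ are at distance $|\log(r/r')|$. The points of $\P^1(K)$ are ends of $\Hyp$. The points with $r\in|K^*|$ are said to be of type II, and they are dense in every segment.

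The {\bf directions} at $\zeta_{a,r}$ are the open disks of radius $r$ in $\overline D(a,r)$, together with the complement of $\overline D(a,r)$ in $\P^1(K)$. If $B=D(a,r)$, we write $\del B=\zeta_{a,r}$. The points $\zeta_{x,r'}$ with $x\in B$ and $r'<r$ are said to lie {\bf inside} $B$. For $\phi\in K(z)^*$, the function $\log|\phi|_\zeta$ is piecewise linear on segments. Its slope in a direction $B$ is $-\ord_B\phi$, where $\ord_B$ is the number of zeros minus the number of poles in $B$.

A nonconstant $f\in K(z)$ maps $\Hyp$ onto itself. It is piecewise linear on segments and multiplies lengths locally by positive integers. It maps any disk without poles onto a disk of the same kind, and the associated points of $\Hyp$ correspond. We need two consequences of residue characteristic zero; compare \cite{Fa}, \cite{FRL}. The first is
\begin{equation}\label{tame}
|f'|_\zeta\,\diam\zeta=\diam f(\zeta).
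\end{equation}
At a type II point, this says that a nonconstant function over the residue field has nonzero derivative. The general case follows by continuity.

The second is the Riemann--Hurwitz formula. If a component of the preimage of an open disk has $b$ boundary points and degree $n\geq b$, then it contains $n+b-2$ critical points. This gives the following.

\begin{lemma}\label{pullback}
Suppose $f(\infty)=\infty$, and let $B\subset K$ be an open disk whose preimage contains at most one critical point, counted with multiplicity. Then $f^{-1}(B)$ is a disjoint union of open disks, each mapping onto $B$. On those without a critical point, $f$ is a bijection that multiplies all distances by the constant $|f'|$.
\end{lemma}

\bigskip\noindent{\bf The Julia set.}
The Julia set $J=J(f)\subset\P^1(K)$ is closed and totally invariant. Its complement is the Fatou set, which contains the non-repelling fixed points. Such a fixed point always exists, by the index formula $\sum 1/(1-\lambda_i)=1$ for the multipliers.

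Given $x$, choose $M_n\in\operatorname{PGL}_2(\O)$ sending $f^n(x)$ to $0$, and write $M_nf^nM_0^{-1}=\sum_{j\geq1}a_{nj}z^j$. By the Schwarz lemma,
\begin{equation}\label{criterion}
x\notin J\iff\mbox{there is }r>0\mbox{ with }|a_{nj}|r^j\leq1\mbox{ for all }n,j.
\end{equation}
The $M_n$ can be taken over the field generated by $x$ and the coefficients of $f$. So the condition $x\in J$ depends only on the absolute value of that field.

\bigskip\noindent{\bf The norm.}
For a rational quadratic differential $q=\phi(z)\,dz^2$, put
$$\|q\|_\zeta=|\phi|_\zeta\,(\diam\zeta)^2.$$
By (\ref{tame}), $\|f^*q\|_\zeta=\|q\|_{f(\zeta)}$. In particular the definition does not depend on the coordinate. For $q\neq0$, the slope of $\log\|q\|_\zeta$ in a direction $B$ is
\begin{equation}\label{slope}
-2-\ord_Bq,\qquad\mbox{and}\qquad\sum_B\ord_Bq=-4,
\end{equation}
where the sum is over the directions at $\zeta$. The push-forward $f_*q$ is given by the trace of $\phi/(f')^2$, and the preimages of $\zeta$ are the extensions of the absolute value $\zeta$. Hence
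\begin{equation}\label{push}
\|f_*q\|_\zeta\leq\max_{f(\zeta')=\zeta}\|q\|_{\zeta'}.
\end{equation}

Suppose $q\neq0$ has only simple poles. By (\ref{slope}), the slope is at most $-2$ in a direction without poles, and it is eventually $-1$ along a ray ending at a pole. So
$$\|q\|=\sup_\zeta\|q\|_\zeta$$
is finite and attained. The set $\Sigma(q)$ on which it is attained is a finite union of points and compact segments in the convex hull of the poles.

\bigskip\noindent{\bf An orthonormal basis.}
Write $m_x=1/(z-x)$. For $S\subset\O$, let $E(S)$ be the space of finite sums $\phi=\sum_{x\in S}a_xm_x$, with the norm
$$\|\phi\|=\sup\{|\phi|_\zeta(\diam\zeta)^2:\ \zeta=\zeta_{a,r},\ a\in\O,\ r\leq1\}.$$
For a function $\eta$ on $S$, put $\langle\phi,\eta\rangle=\sum a_x\eta(x)$. Let $Q(S)\subset E(S)$ be the subspace on which the pairings with $1$, $z$ and $z^2$ vanish. Via $\phi\mapsto\phi\,dz^2$, this is the space of quadratic differentials whose poles are simple and lie in $S$. The two norms agree on it.

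\begin{lemma}\label{basis}
Let $S=\{x_1,\dots,x_n\}\subset\O$. For $j\geq2$, let $x_j'$ be a nearest point to $x_j$ among $x_1,\dots,x_{j-1}$. Put
$$e_1=m_{x_1},\qquad e_j=\frac{m_{x_j}-m_{x_j'}}{x_j-x_j'}=\frac1{(z-x_j)(z-x_j')}.$$
Then $\|\sum b_je_j\|=\max|b_j|$.
\end{lemma}

\proof
We have $\|e_j\|\leq1$, because $|z-x|_\zeta\geq\diam\zeta$. Let $\phi=\sum b_je_j$. Its residue at $x_n$ is $b_n/(x_n-x_n')$. For $r<|x_n-x_n'|$, Cauchy's estimate at $\zeta_{x_n,r}$ shows that $r$ times the absolute value of this residue is at most $\|\phi\|$. So $|b_n|\leq\|\phi\|$. (When $n=1$, let $r\to1$.) Now subtract $b_ne_n$ and use induction.
\qed

\bigskip
The lemma has two consequences. First, if $|\eta(x)|\leq C$ and $|\eta(x)-\eta(y)|\leq C|x-y|$ on $S$, then
\begin{equation}\label{pairing}
|\langle\phi,\eta\rangle|\leq C\|\phi\|.
\end{equation}
Second, the norm of $m_{x_1}\wedge\cdots\wedge m_{x_n}$ in the top exterior power of $E(S)$ is
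\begin{equation}\label{volume}
\vol(S)=\prod_{j=2}^n|x_j-x_j'|,
\end{equation}
and so this product does not depend on the ordering of $S$.

\bigskip
\section{A consequence of the complex contraction principle}\label{transfer}

In this section we show that a differential which is almost invariant under $f_*$ is almost proportional to its pull-back. This is the only point of the proof where complex analysis is used.

\begin{prop}\label{phase}
Let $f\in K(z)$ be nonconstant, and let $q\neq0$ be a quadratic differential with simple poles. Then $\|q\|_{f(\zeta)}/\|q\|_\zeta$ is constant on each component of
$$\Omega=\{\zeta\in\Hyp:\ \|q\|_\zeta>\|q-f_*q\|\}.$$
\end{prop}

\proof
The ratio is $|f^*q/q|_\zeta$. It is enough to show that its logarithm has slope zero in every direction at each type II point $\zeta\in\Omega$. Put $\psi=q-f_*q$; it has only simple poles. Choose the coordinate so that $\zeta=\zeta_{0,1}$ and the poles of $\psi$ lie in $\O$. Scale $q$ so that $\|q\|_\zeta=1$. Write
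$$q=\phi\,dz^2,\qquad f^*q/q=\beta h,$$
where $\beta\in K^*$, and $\phi$ and $h$ are quotients of polynomials of Gauss norm one. We must show that the reduction $\bar h$ is constant. By Lemma \ref{basis},
$$\psi=\sum b_je_j\,dz^2,\qquad b_j\in\mathfrak m.$$

\medskip\noindent{\bf Specialization.}
Let $R\subset\O$ be a finitely generated $\Q$-algebra that contains the $b_j$, the poles $x_j$ of $\psi$, and the coefficients of numerators and denominators of $f$, $\phi$, $h$ and $\beta$. There is a nonzero $r_0\in R$ such that every homomorphism $R\to\C$ not vanishing at $r_0$ preserves the following: the degree of $f$, the distinctness of the $x_j$, the fact that $q$ is nonzero with simple poles, and the identities $\psi=q-f_*q$ and $f^*q=\beta hq$.

Embed $R/(R\cap\mathfrak m)$ in $\C$. This gives a complex point of $\operatorname{Spec}R$. Since $r_0$ is not a zero divisor in $R\otimes_\Q\C$, there is a holomorphic arc through this point on which $r_0$ does not vanish identically. Let $w$ be the parameter of the arc. For small $w\neq0$ we obtain complex objects $f_w$, $q_w$, $\psi_w$, $h_w$, $\beta_w$, with
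$$b_j(w)=O(w),\qquad |x_j(w)-x_j'(w)|\geq|w|^M$$
for some $M$.

On a fixed large disk $\{|z|\leq\rho\}$, the integral of $|e_j|$ is $O(\log|w|^{-1})$. Outside that disk, the maximum principle gives $|\psi_w/dz^2|=O(|w||z|^{-4})$. Therefore
\begin{equation}\label{small}
\int_{\hat\C}|\psi_w|\to0\qquad\mbox{as }w\to0.
\end{equation}

\medskip\noindent{\bf The complex inequality.}
Let $\mu=\overline{q_w}/|q_w|$, and let $\theta_w$ be the argument of $f_w^*q_w/q_w$. Then
$$\int|q_w|e^{-i\theta_w}=\int q_w\,f_w^*\mu=\int(f_{w*}q_w)\,\mu=\int|q_w|-\int\psi_w\,\mu.$$
Taking real parts,
\begin{equation}\label{cosine}
\int|q_w|(1-\cos\theta_w)\leq\int|\psi_w|.
\end{equation}
Choose a small disk $U\subset\C$ whose closure avoids the zeros of the reduced numerators and denominators of $\phi$ and $h$. On $U$ we have $\phi_w\to\bar\phi$ and $h_w\to\bar h$ uniformly. Let $w\to0$ along a sequence on which $\arg\beta_w$ converges, say to $\alpha$. By (\ref{small}) and (\ref{cosine}),
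$$\int_U|\bar\phi|\,\bigl(1-\cos(\alpha+\arg\bar h)\bigr)=0.$$
So $\bar h$ has constant argument on $U$, and it is constant.
\qed

\bigskip
\section{Disks around the postcritical set}\label{disks}

In this section we surround the points of $P$ by disks that pull back to disks of the same kind. In \S\S\ref{disks}--\ref{determinant}, $K$ is the completion of an algebraic closure of $K_0=k((t))$. The map $f\in K_0(z)$ is free of relations, has its critical points in $K_0$, and has a non-repelling fixed point at $\infty$. We assume that $f$ is {\em not} hyperbolic. Thus $P$ is an infinite subset of $J\cap K_0$, disjoint from $\Crit$.

\bigskip\noindent{\bf Levels.}
For $N\geq1$, let $A_N=f^{-N}(\infty)-\{\infty\}$. These are increasing finite subsets of the Fatou set. They contain the finite poles of $f$, of which there are $d-1$, since $\infty$ is not a critical value.

Let $D$ be a disk that meets $J$. Then some iterate of $D$ meets $A_1$. For otherwise all the iterates are disks that meet the bounded set $J$ and miss $A_1$. They are then uniformly bounded, and the $f^n$ are equicontinuous on $D$. In particular, $\bigcup A_N$ accumulates at every point of $J$.

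Given $A=A_N$ and $x\notin A$, put
$$\rho(x)=\dist(x,A),\qquad B_x=D(x,\rho(x)).$$
We call the disks $B_x$ with $x\in P$ the {\bf $P$-disks}. Any two of them are equal or disjoint.

\begin{lemma}\label{anchors}
For large $N$, each $P$-disk contains at most one critical value, and it contains no critical value outside $J$.
\end{lemma}

\proof
Let $w\in V-J$. The distance from $w$ to $P$ is positive. It is attained at some $y\in P$, because $|K_0^*|$ is discrete. For large $N$ we have $\rho(y)\leq|y-w|$. Then for every $x\in P$,
$$\rho(x)\leq\max\{|x-y|,\rho(y)\}\leq|x-w|,$$
so $w\notin B_x$. Similarly, $\rho(v)\leq|v-v'|$ for all distinct $v,v'\in V_J$ once $N$ is large.
\qed

\bigskip
Fix such an $N$, and write $A=A_N$. Rescale $z$ by a power of $t$ so that $A\cup V\cup J\subset\O$. Put
$$\delta=\dist(A,P)\in(0,1].$$
The {\bf level} $\lev D$ of a disk $D$ that meets $J$ is the least $n\geq0$ such that $f^n(D)$ meets $A$. It is finite, and it does not increase when $D$ is enlarged. If it is positive, then $f(D)$ is a disk of level $\lev D-1$.

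Let $\T\subset\Hyp$ be the convex hull of $P$. Its points have the form $\zeta_{x,r}$ with $x\in P$ and $r\leq1$. The level of such a point is defined to be the level of its disk. A point of $\T$ has positive level exactly when it lies inside a $P$-disk. A point of level zero has $r\geq\delta$, and therefore
\begin{equation}\label{diameter}
\mbox{any two points of level zero are at distance at most }2\log\delta^{-1}.
\end{equation}

\begin{lemma}\label{markov}
Let $B$ be an open disk contained in a $P$-disk. Then $f^{-1}(B)$ is a disjoint union of open disks that miss $A$. If $\zeta$ and $f(\zeta)$ both lie in $\T$, and at least one of them has positive level, then $\lev\zeta=\lev f(\zeta)+1$.
\end{lemma}

\proof
The first statement follows from Lemmas \ref{pullback} and \ref{anchors} and the inclusion $f(A)\subset A\cup\{\infty\}$. If $f(\zeta)$ has positive level, it lies inside a $P$-disk. Then $\zeta$ lies inside one of the disks of the preimage, so $\zeta$ has positive level. If $\zeta$ has positive level, its disk has no pole and maps onto the disk of $f(\zeta)$.
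\qed

\bigskip
\section{The uniform contraction principle}\label{contraction}

In this section we study the differentials $q\in Q(P)$ with $\|q-f_*q\|<\|q\|$. We show that they are detected by finitely many linear functionals, and that the ratio of the two norms is bounded. We always scale $q$ so that $\|q\|=1$, and we write
$$u(\zeta)=\log\|q\|_\zeta,\qquad\Sigma=\Sigma(q)=\{u=0\}\subset\T.$$

\begin{lemma}\label{top}
If $\|q-f_*q\|<1$, then every point of $\Sigma$ has a preimage in $\Sigma$, and every point of $\Sigma$ has level zero.
\end{lemma}

\proof
At $\zeta\in\Sigma$ we have $\|f_*q\|_\zeta=1$, so (\ref{push}) gives a preimage in $\Sigma$. The disk of each point of $\Sigma$ contains one of the finitely many poles of $q$, and its radius is bounded below. Hence the level is bounded on $\Sigma$. If its maximum were positive, then by Lemma \ref{markov} a preimage of a point of maximal level would have larger level.
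\qed

\bigskip\noindent{\bf Finitely many residues.}
For an open disk $B$ and $q=\phi\,dz^2$, let $\Res(q,B)$ be the sum of the residues of $\phi$ in $B$. Let $\F$ be the finite family consisting of
\begin{itemize}
\item[(i)] the disks $D(a,r)$ with $a\in A$, $r\in|K_0^*|$ and $\delta\leq r\leq1$, and
\item[(ii)] the disks $f^j(B_v)$ with $v\in V_J$ and $0\leq j<\lev B_v$.
\end{itemize}

\begin{prop}\label{residues}
If $q\in Q(P)$ and $\Res(q,B)=0$ for all $B\in\F$, then $\|q-f_*q\|\geq\|q\|$.
\end{prop}

\proof
Suppose $\|q-f_*q\|<\|q\|=1$. Choose $\zeta\in\Sigma$ at which at most one direction leads into $\Sigma$. All slopes of $u$ at $\zeta$ are at most $0$, and at most one is equal to $0$. By (\ref{slope}), at least two directions have slope $-1$, and at least three contain poles. So $\zeta=\zeta_{x,|x-y|}$ for two poles $x,y\in K_0$, and some open disk $B$ with $\del B=\zeta$ has slope $-1$.

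Near the boundary of $B$, the dominant term of the Laurent series of $\phi$ is the term of degree $-1$. Therefore $\Res(q,B)\neq0$. It remains to show that $B\in\F$. If $B$ meets $A$, it is of type (i). If not, it is a $P$-disk, because it contains a pole and $\zeta$ has level zero.

Call a $P$-disk $B$ {\em heavy} if $\del B\in\Sigma$ and $u$ has slope at least $-1$ in the direction $B$. A heavy disk contains a pole, so there are finitely many. We claim that a heavy disk $B$ with no critical value is the image of a heavy disk.

Let $\zeta_s$ be the point inside $B$ at distance $s$ from $\del B$, on the ray toward a fixed point of $B$. For small $s$ we have $u(\zeta_s)\geq-s>\log\|q-f_*q\|$. By (\ref{push}), some preimage of $\zeta_s$ has $u\geq-s$. The components of $f^{-1}(B)$ are disks mapped bijectively onto $B$, so this preimage lies inside a component $B'$, at distance $s$ from $\del B'$. One component $B'$ occurs for a sequence $s\to0$. Then $\del B'\in\Sigma$, and the slope in the direction $B'$ is at least $-1$. The disk $B'$ contains a pole and misses $A$, and $\del B'$ has level zero. So $B'$ is a heavy $P$-disk. This proves the claim.

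The level increases by one at each backward step, so the process stops. It stops at a $P$-disk containing a critical value, that is, at $B_v$ for some $v\in V_J$. Thus $B$ is of type (ii).
\qed

\bigskip\noindent{\bf The uniform estimate.}

\begin{theorem}\label{uniform}
Every $q\in Q(P)$ satisfies $\|q\|\leq\delta^{-2}\|q-f_*q\|$.
\end{theorem}

\proof
Suppose $\|q\|=1$ and $\|q-f_*q\|=e^{-H}$ with $0<H\leq\infty$. By Proposition \ref{phase}, $u\circ f-u$ is constant on each component of $\Omega=\{u>-H\}$.

Finitely many components of $\Omega$ meet $\Sigma$. Let $\Omega_1$ be one of them. By Lemma \ref{top}, there is $\zeta'\in\Sigma$ with $f(\zeta')\in\Sigma\cap\Omega_1$. On the component $\Omega_2$ containing $\zeta'$ we have $u\circ f=u$, and hence $f(\Omega_2)\subset\Omega_1$. Repeating this, we find a cycle of components. Their union $\Omega_0$ meets $\Sigma$ and satisfies
$$f(\Omega_0)\subset\Omega_0,\qquad u\circ f=u\mbox{ on }\Omega_0.$$

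Start at a point $\zeta_0\in\Sigma\cap\Omega_0$. By (\ref{slope}), some direction $B$ at $\zeta_0$ has $\ord_Bq<0$. The order is additive when a direction is subdivided, so we can go on choosing forward directions of negative order. This gives a ray from $\zeta_0$ to a pole, along which $u$ has slope at least $-1$ and tends to $-\infty$. Fix $0<s<H$. Let $\gamma$ be the initial segment of the ray, up to the first point $\omega$ with $u(\omega)=-s$. Then $\gamma\subset\Omega_0$.

The map $f^n$ preserves $u$ on $\gamma$ and does not shrink lengths locally. So $u$ has slope at least $-1$ along the path $f^n\circ\gamma$, with respect to arclength. This path may backtrack, but it passes forward through each point of the segment $[f^n(\zeta_0),f^n(\omega)]$. Therefore $u$ has slope at least $-1$ along that segment.

This has two consequences. The segment has length at least $s$, since $u$ falls from $0$ to $-s$ along it. Also, by (\ref{slope}), each of its forward directions contains a pole. As $f^n(\zeta_0)\in\Sigma\subset\T$, it follows that $f^n(\omega)\in\T$.

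By Lemma \ref{markov}, the level of $f^n(\omega)$ decreases as long as it is positive. So it is zero for some $n$. The point $f^n(\zeta_0)$ also has level zero, and (\ref{diameter}) gives $s\leq2\log\delta^{-1}$. Hence $H\leq2\log\delta^{-1}$.
\qed

\bigskip
\section{Rigidity}\label{determinant}

In this section we prove Theorem \ref{rigidity}. We keep the assumptions of \S\ref{disks}, and we show that some tangent vector is not Lipschitz.

\bigskip\noindent{\bf The operator.}
Define $\Psi:E(P)\to E(P\cup V)$ as follows. For $\phi=\sum a_xm_x$, put
$$\Psi\phi=\phi-\sum_{x\in P}\frac{a_x}{f'(x)}\,m_{f(x)}-\sum_{c\in\Crit}\frac{\phi(c)}{f''(c)}\,m_{f(c)}.$$
If $\phi\in Q(P)$, then $f_*(\phi\,dz^2)$ is holomorphic at $\infty$. Its poles are simple and lie in $f(P)\cup V$, and the two sums above list its residues. So $\Psi=1-f_*$ on $Q(P)$.

Fix a set $S_0\subset P$ of three points. Then $E(P)=Q(P)\oplus E(S_0)$. The component of $\phi$ in $E(S_0)$ is determined linearly by the pairings of $\phi$ with $1$, $z$ and $z^2$.

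Let
$$\Phi:E(P)\to E(P\cup V)/E(V)$$
be the map induced by $\Psi$, where the target has the quotient norm. If we list the points of $V$ first in Lemma \ref{basis}, the later basis vectors give an orthonormal basis of the quotient.

\begin{lemma}\label{inverse}
If every tangent vector at $f$ is Lipschitz, there is $C_0\geq1$ such that $\|\phi\|\leq C_0\|\Phi\phi\|$ for all $\phi\in E(P)$.
\end{lemma}

\proof
The tangent vectors at $f$ are the functions $\xi$ of the form
$$\frac{\xi(z)}{f'(z)}=\alpha(z)+\sum_{c\in\Crit}\frac{\xi(c)}{f''(c)(z-c)},$$
where $\alpha$ is a polynomial of degree at most two. The polynomial $\alpha$ and the values $\xi(c)$ can be prescribed arbitrarily. Suppose that $\eta$ satisfies (\ref{motion}). Using $\sum a_x/(x-c)=-\phi(c)$, we find
\begin{equation}\label{duality}
\langle\Psi\phi,\eta\rangle
=-\sum_xa_x\frac{\xi(x)}{f'(x)}-\sum_c\frac{\phi(c)\,\xi(c)}{f''(c)}
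=-\langle\phi,\alpha\rangle.
\end{equation}

Write $\Psi\phi=\psi+\psi'$ with $\psi'\in E(V)$ and $\|\psi\|=\|\Phi\phi\|$. We apply (\ref{duality}) and (\ref{pairing}) to $2d+1$ fixed tangent vectors. The implied constants below do not depend on $\phi$.

First take $\alpha\in\{1,z,z^2\}$ and all $\xi(c)=0$. Then $\eta$ vanishes on $V$, so $|\langle\phi,\alpha\rangle|=O(\|\psi\|)$. Thus $\phi=q+\phi_0$, with $q\in Q(P)$, $\phi_0\in E(S_0)$ and $\|\phi_0\|=O(\|\psi\|)$.

Next take $\alpha=0$, with one $\xi(c)$ equal to $1$ and the others equal to $0$. This shows that each residue of $\psi'$ is $O(\|\psi\|)$. Hence $\|\Psi\phi\|=O(\|\psi\|)$.

Since $E(S_0)$ is finite dimensional, it follows that $\|q-f_*q\|=\|\Psi\phi-\Psi\phi_0\|=O(\|\psi\|)$. By Theorem \ref{uniform}, $\|q\|=O(\|\psi\|)$.
\qed

\bigskip\noindent{\bf The determinant.}
Put $P_n=\{f^j(v):v\in V_J,\ 0\leq j<n\}$. The map $\Phi$ restricts to
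$$\Phi_n:E(P_n)\to E(P_{n+1}\cup V)/E(V).$$
The source has the basis $m_x$ with $x\in P_n$, and the target has the basis $m_{f(x)}$ with $x\in P_n$. In these bases $\Phi_n$ is triangular, with diagonal entries $-1/f'(x)$. In particular it is invertible. Let $|\det\Phi_n|$ be the absolute value of its determinant in {\em orthonormal} bases.

\begin{lemma}\label{decay}
As $n\to\infty$, $|\det\Phi_n|\to0$.
\end{lemma}

\proof
By (\ref{volume}) and the chain rule,
\begin{align*}
|\det\Phi_n|&=\frac{\vol(P_{n+1}\cup V)}{\vol(V)\,\vol(P_n)}\prod_{v\in V_J}\frac1{|(f^n)'(v)|}\\
&\leq\frac1{\vol(V)}\prod_{v\in V_J}\frac{\dist(f^n(v),P_n)}{|(f^n)'(v)|}.
\end{align*}
For the inequality, list the points of $P_n$ first, and note that all distances are at most $1$.

Fix $v\in V_J$, and put $s_n=\delta\cdot\dist(f^n(v),P_n)$. The disk $D_n=D(f^n(v),s_n)$ lies in a $P$-disk and misses $P_n$. For $j=n-1,\dots,0$, let $D_j$ be the component of $f^{-1}(D_{j+1})$ that contains $f^j(v)$.

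Suppose $D_{j+1}$ is an open disk that lies in a $P$-disk and misses $P_{j+1}$. It contains no critical value, by Lemma \ref{anchors} and because $V_J\subset P_{j+1}$. So $D_j$ is an open disk mapped bijectively onto $D_{j+1}$. It misses $A$ and $P_j$, and therefore it lies in a $P$-disk.

By induction, $D_0$ is the open disk about $v$ of radius $s_n/|(f^n)'(v)|$, and its level is greater than $n$. Every fixed disk about $v$ has finite level, so this radius tends to zero. Thus each factor of the last product tends to zero. The product is not empty, since $f$ is not hyperbolic.
\qed

\bigskip\noindent{\bf Proof of Theorem \ref{rigidity}.}
Suppose that $f$ is not hyperbolic and that every tangent vector is Lipschitz. Choose the basis of Lemma \ref{basis} for $E(P_{n+1}\cup V)$, with the points of $V$ listed first. Let $X_n\subset E(P_n)$ be the subspace of those $\phi$ such that
\begin{itemize}
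\item[(i)] $\phi\in Q(P)$,
\item[(ii)] $\Res(\phi,B)=0$ for all $B\in\F$, and
\item[(iii)] the first $2d-2$ coordinates of $\Psi\phi$ vanish.
\end{itemize}
Its codimension is at most $M=3+\#\F+(2d-2)$, which does not depend on $n$. For $\phi\in X_n$, Proposition \ref{residues} gives
$$\|\Phi\phi\|=\|\Psi\phi\|\geq\|\phi\|.$$

By row reduction with maximal pivots, the subspace $\Phi_n(X_n)$ has an orthonormal basis that extends to an orthonormal basis of the target of $\Phi_n$. The inverse $\Phi_n^{-1}$ sends the basis vectors in $\Phi_n(X_n)$ to vectors of norm at most $1$. By Lemma \ref{inverse}, it sends the others, of which there are at most $M$, to vectors of norm at most $C_0$. Therefore $|\det\Phi_n|\geq C_0^{-M}$ for all $n$. This contradicts Lemma \ref{decay}.
\qed

\bigskip
\section{Generic degenerations}\label{generic}

In this section we deduce Theorems \ref{density} and \ref{divisor} from a single statement. We first record that no critical relation holds identically.

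\begin{lemma}\label{free}
The maps that are not free of relations lie in a countable union of proper subvarieties of $\Rat_d$, which are defined over $\Q$ and invariant under conjugation.
\end{lemma}

\proof
Each relation is a closed condition of this kind, so we need only one map that is free of relations. Take $h\in\C(z)$ of degree $d$ with $2d-2$ distinct finite critical values. Choose $a\in\C$ with $h(a)$ finite and not a critical value, and put $g=a+th$. Then $g$ contracts the disk $D(a,1)\subset\L$ to a fixed point $p$. For each critical point $c$ and each $n\geq1$,
$$g^n(c)-p=t^nh'(a)^{n-1}(h(c)-h(a))+O(t^{n+1}).$$
These points are pairwise distinct and lie in $D(a,1)$, which contains no critical point.
\qed

\begin{prop}\label{abhyankar}
Let $k_0$ be a subfield of $\C$. Let $\tau,s_1,\dots,s_n\in\L$ satisfy $0<|\tau|<1$ and $|s_i|=1$, and suppose that the residues of the $s_i$ are algebraically independent over $k_0$. Let $f\in\Rat_d(\L)$ have coefficients algebraic over $F=k_0(\tau,s_1,\dots,s_n)$. If $[f]$ lies on no proper subvariety of $M_d$ defined over $k_0$, then $f$ is free of relations and hyperbolic.
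\end{prop}

\proof
The map is free of relations by Lemma \ref{free}. After conjugating over the algebraic closure of $F$, we may assume that $\infty$ is a non-repelling fixed point. Let $F'\subset\L$ be a finite extension of $F$ that contains the coefficients and the critical points of $f$.

For polynomials $c_j\in k_0[s_1,\dots,s_n]$, the absolute value of $\sum c_j\tau^j$ is $|\tau|^{j_0}$, where $j_0$ is the least index with $c_{j_0}\neq0$. So $F$ embeds isometrically in $k((\tau))$, where $k$ is an algebraic closure of $k_0(s_1,\dots,s_n)$. The embedding extends to an isometric embedding of $F'$ in $K_0=k((\tau^{1/e}))$ for some $e$. By (\ref{criterion}), it is enough to prove that $f$ is hyperbolic as a map over $K_0$.

Extend the derivations $\del/\del s_i$ to $k$, and let them act on the coefficients of series. Together with $\tau\,d/d\tau$, they give $n+1$ derivations $\del$ of $K_0$, each satisfying $|\del x|\leq|x|$. Their restrictions to $F'$ form a basis for the derivations of $F'$ over $k_0$.

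Let $\xi=\del f$ be the tangent vector obtained by applying $\del$ to the coefficients of $f$. By the chain rule,
$$\del(f(x))=f'(x)\,\del x+\xi(x)\qquad\mbox{for }x\in P\cup\Crit.$$
So $\eta(x)=\del x$ satisfies (\ref{motion}), and $|\eta(x)-\eta(y)|\leq|x-y|$. Hence $\del f$ is Lipschitz. The vectors tangent to the conjugacy class of $f$ are also Lipschitz. They have the form $\eta\circ f-f'\eta$, where $\eta$ is a polynomial of degree at most two.

The point $[f]$ identifies $k_0(M_d)$ with a subfield of $F'$, and every derivation of this subfield extends to $F'$. So the vectors $\del f$ project to a spanning set of the tangent space of $M_d$ at $[f]$. At a generic point of $M_d$, the kernel of this projection is the tangent space to the conjugacy class. The Lipschitz vectors form a linear subspace, so every tangent vector is Lipschitz. Now apply Theorem \ref{rigidity}.
\qed

\bigskip\noindent{\bf Proof of Theorem \ref{density}.}
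Let $y\in\L^{2d+1}$ be the coordinates of a given map in a standard affine chart of $\P^{2d+1}\supset\Rat_d$. Fix $N$, and let $p$ be the sum of the terms of $y$ of order at most $N$. Then $p$ has entries in $k_0[t^{\pm1/e}]$, for some $e$ and some finitely generated field $k_0\subset\C$. Choose $s\in\C^{2d+1}$ with entries algebraically independent over $k_0$. This excludes a countable union of hypersurfaces. Consider the open polydisk
$$W=\{y'\in\L^{2d+1}:\ \max_i|y_i'-p_i-t^Ns_i|<|t|^N\}.$$
For $y'\in W$, the elements $(y_i'-p_i)/t^N$ have algebraically independent residues. In particular the $y_i'$ are algebraically independent over $k_0$, and they define a point of $\Rat_d(\L)$. Proposition \ref{abhyankar} applies to these elements, with $\tau=t^{1/e}$. So every map in $W$ is hyperbolic. The polydisk $W$ lies within $|t|^N$ of $y$, and $N$ is arbitrary.
\qed

\bigskip\noindent{\bf Proof of Theorem \ref{divisor}.}
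Let $k_0$ be a finitely generated field over which $X$, $Y$ and the inclusion $M_d\subset X$ are defined. Choose $\tau,s_1,\dots,s_{2d-3}\in k_0(X)$, regular at the generic point of $Y$, such that $\tau$ is a local equation for $Y$ and the $s_i$ restrict to a transcendence basis of $k_0(Y)$. These functions form a transcendence basis of $k_0(X)$. Let $Z$ be the union of the proper subvarieties of $Y$ defined over $k_0$.

If $\Delta(0)\in Y-Z$ and $\Delta(\D)\not\subset Y$, then $\tau\circ\Delta$ is a nonzero series vanishing at $t=0$. The series $s_i\circ\Delta$ have constant terms that are algebraically independent over $k_0$. Hence all these series are algebraically independent over $k_0$. So $\Delta$ defines a generic point of $M_d$, algebraic over the field that they generate. It has a representative in $\Rat_d$ over the algebraic closure of that field, and Proposition \ref{abhyankar} applies.
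\qed

\bigskip
\section{Growth of the Lyapunov exponent}\label{lyapunov}

In this section we prove Corollary \ref{rational}. DeMarco and Mavraki \cite{DM} proved the rationality of local heights at Fatou points, for families defined over number fields. We give a direct argument for the case that we need.

\begin{lemma}\label{itinerary}
Let $f=f_1/f_2\in\C((t))(z)$, in lowest terms, be free of relations and hyperbolic. Suppose that its critical points lie in $K_0=\C((t))$ and that $\infty$ is a non-repelling fixed point. Let $c$ be a critical point, and put $x_n=f^n(c)$. Then the sequence $\log|f_2(x_n)|$ is eventually periodic or eventually an arithmetic progression.
\end{lemma}

\proof
Choose $R$ so large that on $U=\{|z|>R\}$ the map $f$ has no poles and satisfies $|f(z)|=\sigma|z|$, for a constant $\sigma\geq1$. If the orbit enters $U$, the sequence is eventually an arithmetic progression. Assume from now on that it does not.

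Let $A_\infty=\bigcup A_N$. No critical value $w$ lies in the closure of $A_\infty$. Indeed, by equicontinuity there is a disk $D$ about $w$ such that any iterate of $D$ containing $\infty$ lies in $U\cup\{\infty\}$. So $D\cap A_\infty$ is finite, and it does not contain $w$.

Let $D_w$ be the largest closed disk about $w$ that misses $A_\infty$ and has radius in $|K_0^*|$. The iterates of $D_w$ are closed disks with these same two properties, so $|f_2|$ is constant on each of them. If the orbit enters some $D_w$ twice, then an iterate of $D_w$ meets $D_w$. By maximality it is contained in $D_w$, and the sequence is eventually periodic.

Suppose then that the orbit enters each $D_w$ at most once. Choose $N$ so that, for every $w$, the set $A=A_N$ meets the next larger closed disk about $w$ with radius in $|K_0^*|$. Define $\rho(x)$ and $B_x$ as in \S\ref{disks}. Then $B_w\cap K_0\subset D_w$, so $B_{x_n}$ contains no critical value when $n$ is large. By Lemma \ref{pullback},
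$$\kappa_n=|f'(x_n)|\,\rho(x_n)/\rho(x_{n+1})\geq1$$
for large $n$, with equality exactly when $f(B_{x_n})=B_{x_{n+1}}$.

The orbit is bounded and stays away from $A$, because it avoids $U$. The numbers $\rho(x_n)$ and $\kappa_n$ lie in the discrete value group of $K_0(A)$. So the points $\del B_{x_n}$ range over a finite set. If $\kappa_n>1$ infinitely often, then $|(f^n)'(x_1)|\to\infty$, which is impossible for a Fatou point with bounded orbit. Hence $f(\del B_{x_n})=\del B_{x_{n+1}}$ for large $n$, and these points are eventually periodic. Finally, $|f_2(x_n)|$ is the absolute value of $f_2$ at $\del B_{x_n}$.
\qed

\bigskip\noindent{\bf Proof of Corollary \ref{rational}.}
After replacing $t$ by a root of $t$, we can represent $\Delta$ by a family $f_t$ with meromorphic coefficients that satisfies the hypotheses of Lemma \ref{itinerary}. Let $F_t$ be its homogeneous lift, with escape rate $G_{F_t}=\lim d^{-n}\log\|F_t^n\|$. Choose meromorphic lifts $\tilde c_j(t)$ of the critical points such that $\det DF_t(z)=\prod_j\tilde c_j(t)\wedge z$. By \cite{De2},
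$$L(f_t)=\sum_jG_{F_t}(\tilde c_j(t))-\log d-\frac2d\log|\Res F_t|.$$
By \cite[\S3]{De3},
$$G_{F_t}(\tilde c_j(t))=\lambda_j\log|t|^{-1}+o(\log|t|^{-1}),$$
where $\lambda_j$ is the escape rate of $\tilde c_j$ computed over $\L$. Let $x_n$ be the orbit of the $j$th critical point. Up to a rational number coming from the choice of lift,
$$\lambda_j=\sum_{n\geq0}\frac{\log|f_2(x_n)|}{d^{n+1}}+\lim_{n\to\infty}\frac{\log^+|x_n|}{d^n}.$$
The limit is zero. Indeed, the orbit is either bounded or eventually lies in $U$, where $|x_n|$ grows at most exponentially. The sum is rational by Lemma \ref{itinerary}.
\qed

\bigskip
\section{Final remarks}\label{final}

Theorem \ref{density} concerns the field $\L$, and it does not imply density of hyperbolicity over $\C$. A critical point in the Fatou set over $\L$ may be captured by a rescaling limit, whose complex dynamics is not controlled by the theorem.

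We have not proved the theorem over other non-archimedean fields. Discreteness of the valuation of $K_0$ is essential to our proof of Lemma \ref{anchors}, so fields with larger value group need a further argument. In positive residue characteristic, and in particular over $\C_p$, we know of no substitute for Proposition \ref{phase}.

DeMarco and Mavraki \cite{DM} conjecture that, in an algebraic family over a number field, a marked point that is not preperiodic lies in the Fatou set at every place of the function field. Theorem \ref{divisor} gives this conclusion for the critical points along generic disks. For special algebraic curves the question remains open.

\medskip\noindent{\bf Example.}
In degree two, Theorem \ref{divisor} can be checked by hand on the boundary curves found in \cite{De1}. The family
$$f_t(z)=az+\frac{t}{z-1}$$
crosses the line at infinity of $\overline M_2$. Its critical values are $a\pm2\sqrt{at}$. Over $\L$, it maps the residue class of $z$ onto that of $az$ whenever $z\neq1$. If $a\in\C^*$ is not a root of unity, the critical orbits never return to the class of $1$, and the family is hyperbolic. Over an exceptional curve, an iterate reduces to $z+\tau+1/z$. The same reasoning applies when the orbits of $\pm1$ under this map avoid $0$, and this holds for all transcendental $\tau$. Theorem \ref{divisor} shows that the critical points remain in the Fatou set over every boundary divisor in every degree, where no such formulas are at hand.

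\end{document}
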